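\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\rchi}{\overline{\chi}}
\newcommand{\bt}{b^{(2)}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Isom}{Isom}

\title[The Hanna Neumann inequality in 3-manifold groups]{The Hanna Neumann inequality in hyperbolic 3-manifold and free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

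\begin{document}

\begin{abstract}
The strengthened Hanna Neumann conjecture, proved by Friedman and by Mineyev, is a sharp bound on intersections of subgroups of a free group. Antol\'in and Jaikin-Zapirain extended it to surface groups. We prove the same inequality, with the same constant, in every torsion-free Kleinian group of infinite covolume and in every torsion-free, locally quasiconvex, cubulated hyperbolic group. Both results come from a characterization: a torsion-free virtually free-by-cyclic group satisfies the inequality if and only if it contains no $F_n\rtimes\bbZ$ with $2\le n<\infty$.

In the fundamental group of a finite-volume hyperbolic 3-manifold the inequality fails, even for free subgroups and even if any multiplicative constant is allowed.
\end{abstract}

\maketitle

\section{Introduction}

How large can the intersection of two subgroups of given ranks be? Write $\rchi(H)=\max\{0,-\chi(H)\}$ for the reduced Euler characteristic, so that $\rchi(H)=\rk(H)-1$ for a non-trivial free group $H$. Friedman~\cite{friedman} and Mineyev~\cite{mineyev} proved the strengthened Hanna Neumann conjecture: finitely generated subgroups $H,K$ of a free group $G$ satisfy
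\begin{equation}\label{HN}
\sum_{KgH\in K\backslash G/H}\rchi(K\cap gHg^{-1})\le \rchi(H)\,\rchi(K).
\end{equation}
Equality holds when $\rchi(G)=1$ and $K$ has finite index.

This inequality and the ascending chain condition of Takahasi and Higman are two basic ways in which rank controls the subgroups of a free group. Bering and Lazarovich~\cite{BL} carried the chain condition over to free subgroups of closed hyperbolic 3-manifold groups, with convex cores playing the part of Stallings graphs. Lazarovich and Munro~\cite{LM} have since bounded the ranks of intersections of locally quasiconvex subgroups. They ask whether, for such subgroups of $\Isom(\bbH^d)$, there is a bound depending only on $d$ and the two ranks.

The sharp inequality \eqref{HN} was extended to surface groups by Antol\'in and Jaikin-Zapirain~\cite{AJ}. Their method has been applied to limit groups~\cite{BK} and to graphs of free groups with cyclic edge groups that are hyperbolic relative to virtually abelian subgroups~\cite{FM}. All of these groups are assembled along abelian subgroups. We know of no earlier proof of \eqref{HN} for, say, the fundamental group of a compact hyperbolic 3-manifold with non-empty totally geodesic boundary. Our first two theorems determine which torsion-free Kleinian groups satisfy it.

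\begin{theorem}\label{main kleinian}
Let $G\le\Isom^+(\bbH^3)$ be discrete, torsion-free, and of infinite covolume. Then \eqref{HN} holds for all finitely generated $H,K\le G$.
\end{theorem}

In particular, if $H$ and $K$ are non-trivial and one of them is free, then
\[\rk(H\cap K)-1\le(\rk(H)-1)(\rk(K)-1).\]
It also follows that a non-abelian subgroup of $G$ fixes at most $\rchi(H)$ points of $G/H$. The hypothesis on the covolume is needed even for free subgroups.

\begin{theorem}\label{main lattice}
Let $G\le\Isom^+(\bbH^3)$ be a torsion-free lattice. There are a constant $C$, a free subgroup $K\le G$ of rank two, and free subgroups $H_n\le G$ such that $\rk(H_n)\le Cn$ and $\rk(H_n\cap K)\ge n^2$ for all $n\geq 1$.
\end{theorem}

A hyperbolic group is \emph{locally quasiconvex} if its finitely generated subgroups are quasiconvex, and \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex.

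\begin{theorem}\label{main cubulated}
Let $G$ be a torsion-free, locally quasiconvex, cubulated hyperbolic group. Then \eqref{HN} holds for all finitely generated $H,K\le G$.
\end{theorem}

We deduce Theorems~\ref{main kleinian} and~\ref{main cubulated} from an algebraic statement. A group is \emph{free-by-cyclic} if it has a free normal subgroup, possibly of infinite rank, with cyclic quotient. We use the first $L^2$-Betti number $\bt_1$, which is defined for every subgroup and, in the groups considered here, equals $\rchi$ on the finitely generated ones.

\begin{theorem}\label{main fbc}
Let $G$ be a torsion-free, virtually free-by-cyclic group. The following are equivalent.
\begin{enumerate}
\item $G$ has no subgroup of the form $F_n\rtimes\bbZ$ with $2\le n<\infty$.
\item For all finitely generated $H,K\le G$,
\begin{equation}\label{L2HN}
\sum_{KgH\in K\backslash G/H}\bt_1(K\cap gHg^{-1})\le \bt_1(H)\,\bt_1(K).
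\end{equation}
\end{enumerate}
\end{theorem}

Theorem~\ref{main fbc} also applies to one-relator groups whose two-generator subgroups are free (Corollary~\ref{one relator}). It is a quantitative counterpart to work of Linton~\cite{linton}, who showed that mapping tori of finitely generated free groups are the only obstruction to local quasiconvexity in finitely generated free-by-cyclic groups.

Here is an outline of the proof. Let $L$ be the field of rational functions in variables $z_x$ indexed by $x\in G/H$. The maps $f_j\colon L[G/H]\to L$ given by $x\mapsto z_x^j$ are equivariant and jointly injective. The first $L^2$-homology of $L[G/H]$ has dimension $\bt_1(H)$ over $G$, while over $K$ its dimension is the left side of \eqref{L2HN}. So it is enough to find at most $\bt_1(H)$ of the maps $f_j$ whose common kernel has no first homology over $K$. Linear algebra over $G$ supplies a candidate set. If it fails, we obtain a module whose first homology over the free kernel is non-zero and finite-dimensional. The free factors supporting that homology are permuted by the monodromy, which produces a subgroup $F_n\rtimes\bbZ$.

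The use of generic scalars goes back to Friedman's proof and Dicks's appendix to it~\cite{friedman}. The search for a submodule of small codimension without first homology is the strategy of Jaikin-Zapirain~\cite{JZ-duke} and of~\cite{AJ}, where skew group rings also appear. Comparing homology over a group and a subgroup by an inclusion of coefficients is an idea from Mineyev's proof~\cite{mineyev}, and our use of torsion submodules was suggested by~\cite{JZ-rigid}. The new steps are Lemmas~\ref{finite implies null} and~\ref{descending}. They take the place of the $L^2$-Hall and separability properties used in~\cite{AJ,FM}.

Theorem~\ref{main kleinian} answers the question of Lazarovich and Munro, with the optimal bound, when $d=3$, one of the subgroups is free, and the two generate a torsion-free Kleinian group that is not a lattice. We do not settle the general question. By Theorem~\ref{main lattice}, a general bound could not be linear in each rank.

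\section{Division rings and twisted homology}

This section sets up the homology theory used in the proof. We need two facts about division rings. Recall that a group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\bbZ$. Let $\calD(\Gamma)$ denote the division closure of $\bbQ\Gamma$ in the algebra of operators affiliated with the von Neumann algebra of $\Gamma$.

\begin{fact}\label{linnell ring}
If $\Gamma$ is countable and locally indicable, then $\calD(\Gamma)$ is a division ring. For $\Delta\le\Gamma$, the division subring generated by $\bbQ\Delta$ is $\calD(\Delta)$, representatives of distinct cosets $\Delta\gamma$ are left linearly independent over $\calD(\Delta)$, and $\bt_i(\Delta)=\dim_{\calD(\Gamma)}H_i(\Delta;\calD(\Gamma))$.
\end{fact}

The first sentence is the Atiyah conjecture for locally indicable groups, proved by Jaikin-Zapirain and L\'opez-\'Alvarez~\cite{JL}. For the rest see~\cite{linnell} and~\cite[Chapters 8 and 10]{luck}.

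If a group $N$ acts on a field $L$, we write $L*N$ for the skew group ring, in which $g\lambda=g(\lambda)g$.

\begin{fact}\label{inner rank}
Let a free group $N$ act on a field $L$, and let $\calD$ be a division ring containing $L*N$ and generated by it. Suppose that for every $K\le N$, representatives of distinct cosets $Kg$ are left linearly independent over the division subring generated by $L*K$. Then any $m\times n$ matrix over $L*N$ whose rank over $\calD$ is $r$ is the product of an $m\times r$ and an $r\times n$ matrix over $L*N$.
\end{fact}

Indeed, $L*N$ is a free ideal ring, so the conclusion holds for its universal division ring of fractions~\cite{cohn}. The hypothesis implies that $\calD$ is Hughes-free, and the Hughes-free division ring is the universal one by theorems of Hughes~\cite{hughes} and Lewin~\cite{lewin}. See~\cite{JZ-universal} for the statement for crossed products.

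\begin{lemma}\label{indicable}
A torsion-free, virtually free-by-cyclic group is locally indicable, and its finitely generated subgroups are of type $FP$.
\end{lemma}

\begin{proof}
Let $H$ be a non-trivial finitely generated subgroup, and $H'\le H$ a free-by-cyclic subgroup of finite index. By Feighn and Handel~\cite{FH}, $H'$ is free or is an HNN extension of a finitely generated free group along a free factor. It therefore has a finite classifying space of dimension at most two, and $\chi(H')\le0$. As $H$ is torsion-free, it is of type $FP$, it has cohomological dimension at most two, and $1-b_1(H)+b_2(H)=\chi(H')/[H:H']\le0$; see~\cite[Chapters VIII and IX]{brown}. Hence $b_1(H)\ge1$.
\end{proof}

In the rest of this section, and in Lemmas~\ref{finite implies null} and~\ref{descending}, $G$ is a non-trivial, finitely generated, torsion-free, virtually free-by-cyclic group. Fix a normal subgroup $G'\le G$ of finite index and a decomposition $G'=N\rtimes\langle t\rangle$, with $N$ free and $t$ of infinite order. This is possible also when $G$ is virtually free.

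Fix a countable $G$-set $X$, possibly empty, and let $G$ act on the field
\[L=\bbQ(z_x: x\in X)\]
by permuting the variables. For $K\le G$ put
\[R_K=L*K,\qquad \calD_K=\calD(\bbZ[X]\rtimes K).\]
The group $\bbZ[X]\rtimes G$ is locally indicable and $\calD(\bbZ[X])=L$. By Fact~\ref{linnell ring}, $R_K$ is a subring of the division ring $\calD_G$ and generates the division subring $\calD_K$.

A \emph{module} will mean a left $R_G$-module, that is, an $L$-vector space with a semilinear action of $G$. For a module $M$ and $K\le G$ define the left $\calD_K$-vector space
\[\calH_i^K(M)=\Tor_i^{R_K}(\calD_K,M).\]
Conjugation by $g\in G$ on $\calD_G$, together with the action of $g$ on $M$, gives an isomorphism of groups $\calH_i^K(M)\cong\calH_i^{gKg^{-1}}(M)$.

If $W$ is a right $R_K$-module, then $K$ acts on $W\otimes_LM$ by $g(w\otimes m)=wg^{-1}\otimes gm$. Since $L$ is a field, $\Tor_i^{R_K}(W,M)=H_i(K;W\otimes_LM)$. For $K\le K'$ write $\calD_KK'$ for the left $\calD_K$-span of $K'$ in $\calD_{K'}$. By Fact~\ref{linnell ring} it is isomorphic to $\calD_K\otimes_{R_K}R_{K'}$, so Shapiro's lemma gives
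\begin{equation}\label{shapiro}
\calH_i^K(M)=\Tor_i^{R_{K'}}(\calD_KK',M)=H_i(K';\calD_KK'\otimes_LM),
\end{equation}
naturally in $M$.

For the module $L$ we have $\dim\calH_i^K(L)=\bt_i(K)$. The module $L[G/H]$, with the diagonal action, is a direct sum of $R_K$-modules $R_K\otimes_{R_{K\cap gHg^{-1}}}L$, one for each double coset. Applying Shapiro's lemma in the second variable,
\begin{equation}\label{permutation}
\dim_{\calD_K}\calH_1^K(L[G/H])=\sum_{KgH}\bt_1(K\cap gHg^{-1}).
\end{equation}

\begin{lemma}\label{change of group}
Let $K\le K'\le G$ with $K$ normal in $K'$, and let $M$ be a module.
\begin{enumerate}
\item If $K'/K$ is finite, then $\calH_i^{K'}(M)\cong\calH_i^K(M)$.
\item If $K'/K\cong\bbZ$, then $\calD_KK'$ is a skew Laurent polynomial ring over $\calD_K$, and $\calH_i^{K'}(M)=0$ if and only if $\calH_i^K(M)$ is a torsion $\calD_KK'$-module.
\end{enumerate}
\end{lemma}

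\begin{proof}
By normality $\calD_KK'$ is a subring of $\calD_{K'}$. In the first case it is a domain of finite dimension over $\calD_K$, hence a division ring, hence all of $\calD_{K'}$. Now use \eqref{shapiro}. In the second case it is a skew Laurent polynomial ring by Fact~\ref{linnell ring}, and $\calD_{K'}$ is its Ore division ring of fractions. Ore localization is flat, so \eqref{shapiro} gives $\calH_i^{K'}(M)=\calD_{K'}\otimes_{\calD_KK'}\calH_i^K(M)$.
\end{proof}

Applying the lemma to $K\cap N\le K\cap G'\le K$ shows that, for every $K\le G$,
\begin{equation}\label{going up}
\calH_i^{K\cap N}(M)=0\quad\Longrightarrow\quad\calH_i^K(M)=0.
\end{equation}
Since $K\cap N$ is free, $\calH_i^K$ vanishes for $i\ge2$. Therefore \emph{the functor $\calH_1^K$ is left exact}. Also $\bt_i(K)=0$ for $i\ge 2$, so the Euler--Poincar\'e formula gives
\begin{equation}\label{euler}
\bt_1(K)=\rchi(K)\quad\text{for finitely generated }K\le G.
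\end{equation}
Applying Lemma~\ref{change of group}(2) with $K=1$ shows that $\calH_1$ vanishes over every cyclic subgroup.

Fix a basis $S$ of $N$. For a $\bbZ N$-module $W$,
\begin{equation}\label{cycles}
H_1(N;W)=\Big\{(w_s)\in\bigoplus_{s\in S}W\ :\ \sum_{s\in S}(s-1)w_s=0\Big\}.
\end{equation}
For $K\le N$, the inclusion $\calD_KN\subseteq\calD_N$ thus gives an inclusion
\begin{equation}\label{going down}
\calH_1^K(M)=H_1(N;\calD_KN\otimes_LM)\subseteq H_1(N;\calD_N\otimes_LM)=\calH_1^N(M).
\end{equation}
Call a module $M$ \emph{null} if $\calH_1^N(M)=0$.

\begin{lemma}\label{null}
Let $M$ be a module.
\begin{enumerate}
\item If $M$ is null, then $\calH_1^K(M)=0$ for every $K\le G$.
\item If $M$ has submodules $T_n$ such that $\bigcap_nT_n=0$ and every $M/T_n$ is null, then $M$ is null.
\item If $M$ is a submodule of a left $\calD_G$-vector space, then $M$ is null.
\end{enumerate}
\end{lemma}

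\begin{proof}
Part (1) follows from \eqref{going down} and \eqref{going up}. In (2), the map $\calD_N\otimes_LM\to\prod_n\calD_N\otimes_L(M/T_n)$ is injective because $\calD_N$ has a basis as a right $L$-vector space. By \eqref{cycles}, $\calH_1^N(M)$ injects into $\prod_n\calH_1^N(M/T_n)=0$.

For (3), write $R=R_N$. By left exactness it suffices to show that $\Tor_1^R(\calD_N,V)=0$ for every left $\calD_N$-vector space $V$. As $V$ is a direct limit of finitely presented $R$-modules, it is enough to show that any map from such a module $R^n/R^mA$ to $V$ factors through an $R$-module on which $\Tor_1^R(\calD_N,-)$ vanishes. The map is given by a column $v\in V^n$ with $Av=0$. Let $r$ be the rank of $A$ over $\calD_N$, and factor $A=BC$ as in Fact~\ref{inner rank}. Both factors have rank $r$. So $B$ is injective on $V^r$, whence $Cv=0$ and the map factors through $R^n/R^rC$. The $r$ rows of $C$ are linearly independent over $\calD_N$, so $\Tor_1^R(\calD_N,R^n/R^rC)=0$.
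\end{proof}

\section{Invariant free factors}

Condition (1) of Theorem~\ref{main fbc} enters the proof only through the following lemma.

\begin{lemma}\label{finite implies null}
Suppose $G$ has no subgroup $F_n\rtimes\bbZ$ with $2\le n<\infty$. If $M$ is a module and $\calH_1^N(M)$ has finite dimension over $\calD_N$, then $M$ is null.
\end{lemma}

\begin{proof}
Let $\calK$ be the set of subgroups $K\le N$ with $\calH_1^K(M)\ne0$. It is invariant under conjugation by $G'$ and contains no cyclic group. Suppose that $N\in\calK$.

\begin{claim}\label{support}
There is a finitely generated free factor $N_0$ of $N$ such that, for every $K\in\calK$, some $g\in N$ satisfies $K\cap gN_0g^{-1}\in\calK$.
\end{claim}

\begin{proof}[Proof of claim]
By \eqref{cycles}, $\calH_1^N(M)$ is a subspace of $\bigoplus_{s\in S}\calD_N\otimes_LM$, where $\calD_N$ acts on each summand by left multiplication. Being finite-dimensional, it lies in the summands indexed by a finite set $S_0\subseteq S$. Put $N_0=\langle S_0\rangle$. For $K\le N$, every element of $\calH_1^K(M)$ is also supported on $S_0$, by \eqref{going down}. Comparing \eqref{cycles} for $N$ and for $N_0$ gives
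\[\calH_1^K(M)=H_1(N_0;\calD_KN\otimes_LM)=\Tor_1^{R_{N_0}}(\calD_KN,M).\]
As a right $R_{N_0}$-module, $\calD_KN$ is a direct sum indexed by the double cosets $KgN_0\subseteq N$. The summand for $g$ is isomorphic to $\calD_{g^{-1}Kg}\otimes_{R_{K_g}}R_{N_0}$, where $K_g=g^{-1}Kg\cap N_0$. Since $\calD_{g^{-1}Kg}$ is a right $\calD_{K_g}$-vector space, this summand is a direct sum of copies of $\calD_{K_g}N_0$. By \eqref{shapiro}, $\calH_1^K(M)$ is a direct sum of copies of the groups $\calH_1^{K_g}(M)$. If $K\in\calK$, then some $K_g$ lies in $\calK$, and so does $gK_gg^{-1}$.
\renewcommand{\qedsymbol}{$\lozenge$}
\end{proof}

We now use free factor systems, as in Bestvina, Feighn and Handel~\cite{BFH}. A \emph{system} $\calF$ is the set of all $N$-conjugates of subgroups $B_1,\dots,B_p$, where the $B_i$ are non-trivial and finitely generated and $N=B_1*\dots*B_p*B$ for some subgroup $B$. Its complexity is
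\[c(\calF)=\sum_{i=1}^p(2\rk(B_i)-1).\]
Given a second system $\calF'$, let $\calF\wedge\calF'$ be the set of non-trivial intersections of a member of $\calF$ with a member of $\calF'$. By the Kurosh subgroup theorem $B_i=B_{i1}*\dots*B_{iq_i}*B_i'$, where the $B_{ij}$ represent the $B_i$-conjugacy classes of non-trivial intersections of $B_i$ with members of $\calF'$. Hence $\calF\wedge\calF'$ is a system. Moreover $\sum_j(2\rk(B_{ij})-1)\le2\rk(B_i)-1$, with equality only if $q_i=1$ and $B_{i1}=B_i$. So $c(\calF\wedge\calF')<c(\calF)$ unless $\calF\wedge\calF'=\calF$.

Say that $\calF$ \emph{supports} $M$ if for every $K\in\calK$ there is a member $A\in\calF$ with $K\cap A\in\calK$. By Claim~\ref{support} some system supports $M$. If $\calF$ and $\calF'$ support $M$, then so do $\calF\wedge\calF'$ and $t\calF t^{-1}$. Choose a supporting system $\calF$ of least complexity. Then $t\calF t^{-1}$ also has least complexity, so
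\[\calF=\calF\wedge t\calF t^{-1}=t\calF t^{-1}.\]
Since $N\in\calK$, some $A\in\calF$ lies in $\calK$. It is a finitely generated free group and is not cyclic. As $\calF$ consists of finitely many $N$-conjugacy classes, there are $k\ge1$ and $g\in N$ such that $gt^k$ normalizes $A$. Then $\langle A,gt^k\rangle=A\rtimes\bbZ$, contrary to hypothesis.
\end{proof}

\section{Free-by-cyclic groups}

The next lemma converts information about homology over $G$ into information about homology over all of its subgroups.

\begin{lemma}\label{descending}
Suppose $G$ has no subgroup $F_n\rtimes\bbZ$ with $2\le n<\infty$. Let $M_0\supseteq M_1\supseteq\cdots$ be modules with $\bigcap_nM_n=0$. Suppose that for every $n$ the quotient $M_0/M_n$ has finite dimension over $L$ and the map $\calH_1^G(M_n)\to\calH_1^G(M_0)$ is surjective. Then $M_0$ is null.
\end{lemma}

\begin{proof}
Let $T_n$ be the kernel of the map $M_n\to\calD_G\otimes_{R_G}M_n$, $m\mapsto1\otimes m$, and put $Q_n=M_0/T_n$. We have $\bigcap_nT_n=0$, so by Lemma~\ref{null}(2) it suffices to prove that each $Q_n$ is null.

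The module $M_n/T_n$ is null by Lemma~\ref{null}(3), so $\calH_1^G(M_n/T_n)=0$. The long exact sequence for $T_n\subseteq M_n$ shows that $\calH_1^G(T_n)\to\calH_1^G(M_n)$ is surjective and that $\calH_0^G(T_n)\to\calH_0^G(M_n)$ is injective. The latter map is zero by the definition of $T_n$, so $\calH_0^G(T_n)=0$. In the exact sequence
\[\calH_1^G(T_n)\to\calH_1^G(M_0)\to\calH_1^G(Q_n)\to\calH_0^G(T_n)\]
the first map is therefore surjective and the last term is zero. Thus $\calH_1^G(Q_n)=0$. By Lemma~\ref{change of group}, $\calH_1^N(Q_n)$ is a torsion module over the skew Laurent polynomial ring $\Lambda=\calD_NG'$.

We claim that it is also finitely generated over $\Lambda$. Put $V=M_0/M_n$. Since $M_n/T_n$ is null, the exact sequence $0\to M_n/T_n\to Q_n\to V\to0$ gives an injection of $\Lambda$-modules
\[\calH_1^N(Q_n)\hookrightarrow\calH_1^N(V)=H_1(G';\Lambda\otimes_LV).\]
The group $G'$ is finitely generated, so the right side is a subquotient of a finite direct sum of copies of $\Lambda\otimes_LV$. This is a finitely generated left $\Lambda$-module because $\dim_LV<\infty$. As $\Lambda$ is Noetherian, the claim follows.

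A finitely generated torsion $\Lambda$-module has finite dimension over $\calD_N$. By Lemma~\ref{finite implies null}, $Q_n$ is null.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main fbc}]
Suppose $H=F_n\rtimes\bbZ$ is a subgroup of $G$ with $2\le n<\infty$, and take $K=F_n$. Then $\bt_1(H)=0$ while $\bt_1(K\cap H)=n-1>0$. So (2) implies (1).

Assume (1). Any finite partial sum of the left side of \eqref{L2HN} is a partial sum of the corresponding expression in a finitely generated subgroup containing $H$ and $K$. We may therefore assume that $G$ is finitely generated and non-trivial. Take $X=G/H$ in the construction of $L$, and let $M=L[X]$. For $j\ge0$ define
\[f_j\colon M\to L,\qquad f_j\Big(\sum_x\lambda_xx\Big)=\sum_x\lambda_xz_x^j.\]
These are maps of modules, because $g(z_x)=z_{gx}$. A Vandermonde matrix on distinct variables is invertible, so $\bigcap_j\ker f_j=0$.

By \eqref{permutation}, the $\calD_G$-vector space $\calH_1^G(M)$ has dimension $\bt_1(H)<\infty$. Let $U_j$ be the kernel of the induced map $(f_j)_*\colon\calH_1^G(M)\to\calH_1^G(L)$, and let $U=\bigcap_jU_j$. Choose indices one at a time, each strictly decreasing the intersection of the $U_j$ chosen so far. This gives a set $J$ with
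\[|J|\le\bt_1(H)\qquad\text{and}\qquad\bigcap_{j\in J}U_j=U.\]
For $n\ge 0$ let $M_n\subseteq M$ be the common kernel of the $f_j$ with $j\in J$ or $j<n$; thus $M_0=M$ if $J$ is empty. Each $M_n$ has finite codimension in $M$, and $\bigcap_nM_n=0$. By left exactness, the inclusion $M_n\subseteq M$ identifies $\calH_1^G(M_n)$ with $U$ for every $n$. Lemma~\ref{descending} applies, and $M_0$ is null.

Hence $\calH_1^K(M_0)=0$ by Lemma~\ref{null}(1). Applying the left exact functor $\calH_1^K$ to $0\to M_0\to M\to L^J$ gives an injection
\[\calH_1^K(M)\hookrightarrow\calH_1^K(L)^J.\]
By \eqref{permutation}, the dimension of the source is the left side of \eqref{L2HN}. The dimension of the target is $|J|\,\bt_1(K)\le\bt_1(H)\,\bt_1(K)$.
\end{proof}

\begin{corollary}\label{one relator}
Let $G$ be a one-relator group in which every two-generator subgroup is free. Then \eqref{L2HN} holds for all finitely generated $H,K\le G$.
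\end{corollary}

\begin{proof}
The group $G$ is torsion-free and has negative immersions~\cite{LW1}. It is virtually free-by-cyclic by Kielak and Linton~\cite{KL1}. Louder and Wilton~\cite{LW2} show that its finitely generated one-ended subgroups are co-Hopfian, and that those of bounded rank form finitely many conjugacy classes. A subgroup $F_n\rtimes\bbZ$ would contain the strictly descending chain $F_n\rtimes2^k\bbZ$ of one-ended subgroups of bounded rank. Two of these would be isomorphic, contradicting the co-Hopf property. Now apply Theorem~\ref{main fbc}.
\end{proof}

\begin{remark}
Lemma~\ref{descending} also yields the $L^2$-Hall property of~\cite{AJ} for separable subgroups. Let $G$ be as in the lemma, and let a finitely generated subgroup $H$ be the intersection of finite-index subgroups $G_0\ge G_1\ge\cdots$. Take $X=\emptyset$ and let $M_n$ be the kernel of $\bbQ[G/H]\to\bbQ[G/G_n]$. The finite-dimensional spaces $\calH_1^G(M_n)$ stabilize, so $M_n$ is null for large $n$. For such $n$ the map $H_1(H;\calD(G))\to H_1(G_n;\calD(G))$ is injective.
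\end{remark}

\section{Cubulated groups}

To apply Theorem~\ref{main fbc} we need a free kernel. We obtain one from Kielak's work on residually finite rationally solvable (RFRS) groups. All we use about this class is that its members are locally indicable, that virtually special groups are virtually RFRS~\cite{agol-rfrs,HW}, and the following special case of~\cite[Theorem 5.2]{kielak}.

\begin{fact}\label{novikov}
Let $G$ be a non-trivial finitely generated RFRS group, and let $A$ be a square matrix over $\bbQ G$ that is invertible over $\calD(G)$. There are a finite-index subgroup $G'\le G$ and an epimorphism $\phi\colon G'\to\bbZ$ such that the map of free $\bbQ G'$-modules defined by $A$ becomes invertible over the Novikov rings of $G'$ with respect to both $\phi$ and $-\phi$.
\end{fact}

Here the Novikov ring for $\phi$ consists of the formal sums of elements of $G'$, with rational coefficients, that have finitely many terms in each set $\{\phi\le c\}$.

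Criteria for RFRS groups of cohomological dimension two to be virtually free-by-cyclic appear in~\cite{KL1,FLS}. The next lemma belongs to the same circle of ideas. We prove it because we need a version with no hypothesis on the dimension.

\begin{lemma}\label{virtually fbc}
Let $G$ be a finitely generated, virtually RFRS group with no subgroup $C\rtimes\bbZ$ in which $C$ is finitely generated and non-cyclic. Then $G$ is virtually free-by-cyclic.
\end{lemma}

\begin{proof}
We may assume that $G$ is RFRS and non-trivial. Let $I\subseteq\bbQ G$ be the augmentation ideal. Choose $g_1,\dots,g_r\in G$ so that the elements $1\otimes(g_i-1)$ form a basis of $\calD(G)\otimes_{\bbQ G}I$, and put
\[T=I\Big/\sum_i\bbQ G(g_i-1).\]
Then $T$ is finitely generated and $\calD(G)\otimes_{\bbQ G}T=0$. Hence $T$ is a quotient of the cokernel of a square matrix $A$ that is invertible over $\calD(G)$. Take $G'$ and $\phi$ from Fact~\ref{novikov}, and let $N=\ker\phi$.

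The $\bbQ N$-module $T$ is finitely generated. To see this, let $e$ be the column of generators of $T$ over $\bbQ G'$, so that $A'e=0$ for the matrix $A'$ over $\bbQ G'$ defined by $A$. Truncating the two Novikov inverses of $A'$ gives relations $e=E_+e$ and $e=E_-e$, where $E_\pm$ are matrices over $\bbQ G'$ supported on $\{1\le\pm\phi\le c\}$ for some $c$. Repeated use of these relations shows that $T$ is spanned by the translates $ge_k$ with $|\phi(g)|\le c$, and these form finitely many $N$-orbits.

Let $Y_0$ be the graph with vertex set $G$ and an edge from $g$ to $gg_i$ for all $g$ and $i$. Since $T$ is finitely generated over $\bbQ N$, we can add finitely many free $N$-orbits of edges to obtain a graph $Y$ whose boundary map $\partial\colon C_1(Y;\bbQ)\to I$ is surjective. So $Y$ is connected, and $N$ acts freely on it. The composite
\[\calD(N)\otimes_{\bbQ N}C_1(Y_0;\bbQ)\to\calD(N)\otimes_{\bbQ N}I\to\calD(G)\otimes_{\bbQ G}I=\calD(G)^r\]
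is the natural map $(\calD(N)\otimes_{\bbQ N}\bbQ G)^r\to\calD(G)^r$, which is injective by Fact~\ref{linnell ring}. Therefore the kernel of $1\otimes\partial$ on $\calD(N)\otimes_{\bbQ N}C_1(Y;\bbQ)$ is finite-dimensional, and involves only finitely many $N$-orbits of edges. It contains every cycle of $Y$. Thus all embedded circles of $Y$ project into one finite connected subgraph $Z$ of $N\backslash Y$.

These circles normally generate $\pi_1(Y)$. So $N=\pi_1(N\backslash Y)/\pi_1(Y)$ is the free product of a quotient of $\pi_1(Z)$ and a free group. By Grushko's theorem,
\[N=C_1*\dots*C_p*F,\]
where $F$ is free and each $C_i$ is finitely generated, freely indecomposable and non-cyclic. By the Kurosh subgroup theorem, every automorphism of $N$ permutes the conjugacy classes of the $C_i$. If $p\ge1$, some element of $G'\setminus N$ would therefore normalize $C_1$, giving a subgroup $C_1\rtimes\bbZ$. Hence $p=0$ and $N$ is free.
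\end{proof}

\begin{proof}[Proof of Theorem~\ref{main cubulated}]
By Agol's theorem~\cite{agol-haken}, $G$ is virtually special, hence virtually RFRS. An infinite quasiconvex subgroup of a hyperbolic group has finite index in its normalizer, so $G$ has no subgroup $C\rtimes\bbZ$ with $C$ finitely generated and non-cyclic. Lemma~\ref{virtually fbc} and Theorem~\ref{main fbc} give \eqref{L2HN}. Intersections of two quasiconvex subgroups are finitely generated, so \eqref{euler} turns this into \eqref{HN}.
\end{proof}

\section{Hyperbolic 3-manifold groups}

\begin{proof}[Proof of Theorem~\ref{main kleinian}]
Subgroups of $G$ have infinite covolume. As in the proof of Theorem~\ref{main fbc}, we may assume that $G$ is finitely generated. It is then virtually special, by the work of Agol~\cite{agol-haken} and Wise~\cite{wise}; see~\cite{AFW}.

Suppose $P=C\rtimes\bbZ$ is a subgroup of $G$ with $C$ finitely generated. By Scott's core theorem~\cite{scott}, $C$ and $P$ are fundamental groups of compact aspherical 3-manifolds. In particular $\chi(C)$ is defined and $\chi(P)=0$. The boundary of a compact core of $\bbH^3/P$ thus consists of tori, so $P$ is either abelian of rank at most two or a lattice. It is not a lattice, and hence $C$ is cyclic.

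By Lemma~\ref{virtually fbc}, $G$ is virtually free-by-cyclic; this conclusion is originally due to Kielak and Linton~\cite{KL2}. Theorem~\ref{main fbc} now gives \eqref{L2HN}. By Thurston's hyperbolization theorem, $G$ is isomorphic to a geometrically finite Kleinian group of infinite covolume. In such a group the intersection of two finitely generated subgroups is finitely generated~\cite{hempel}. So \eqref{euler} applies to every term, and \eqref{HN} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main lattice}]
By~\cite{agol-haken,wise}, after passing to a finite-index subgroup we may assume that $b_1(G)\ge2$ and that $G=\Sigma\rtimes\langle t\rangle$, where $\Sigma$ is the fundamental group of a compact surface. Choose a homomorphism $\psi\colon G\to\bbZ$ that vanishes on $t$ but not on $\Sigma$. The subgroup $P=\Sigma\cap\ker\psi$ has infinite index in $\Sigma$, so it is free.

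Fix a finite generating set of $\Sigma$, of size $d$. Let $P_m\le P$ consist of the elements represented by a word whose prefixes all satisfy $|\psi|\le m$. This subgroup is the image of the fundamental group of a connected subgraph of the Schreier graph of $P$ in $\Sigma$ having at most $2m+1$ vertices. Hence $\rk(P_m)\le(2m+1)d$.

Choose $a\in\Sigma$ with $\psi(a)\ne0$. Since $\Sigma$ is non-elementary, after conjugating $a$ in $\Sigma$ we may assume that $a$ and $t$ have no common fixed point at infinity. By ping-pong, after replacing $a$ by a power, there is a power $b$ of $t$ such that $K=\langle a,b\rangle$ is free of rank two. The images of $a$ and $b$ in the free abelian group $G/P$ are independent, so $K\cap P=[K,K]$.

There is an integer $c\geq 1$ such that $[a,b]\in P_c$ and, for every $m$,
\[aP_ma^{-1}\le P_{m+c}\qquad\text{and}\qquad bP_mb^{-1}\le P_{m+c}.\]
Indeed, conjugation by $a$ or $b$ replaces each letter of a word by a word of bounded length with the same value of $\psi$. Set $H_n=P_{2cn}$, a free group of rank at most $5cdn$. It contains the $n^2$ elements
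\[a^ib^j[a,b]b^{-j}a^{-i},\qquad 0\le i,j<n.\]
The group $[K,K]$ is the fundamental group of the square grid, and in its abelianization these elements are the boundaries of distinct squares. They are therefore linearly independent. Since they lie in $H_n\cap K\le[K,K]$, we conclude that $\rk(H_n\cap K)\ge n^2$.
\end{proof}

\end{document}
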